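\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\js}{\langle v_*\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
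\renewcommand{\div}{\operatorname{div}}

\title[Non-existence of distributional solutions to the Boltzmann equation]
{On the typical non-existence of distributional solutions to the hard-sphere Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the hard-sphere Boltzmann equation on $\T^3$ and ask whether the renormalization in the theory of DiPerna and Lions can be dispensed with, i.e.\ whether every datum of finite mass, energy and entropy admits a solution with locally integrable gain and loss terms. The answer is negative. First, for a Baire-generic datum, the gain and loss terms of every DiPerna--Lions solution fail to be integrable near every point of the initial time slice. Secondly, for a dense set of data the same failure occurs at a positive time. The proof adapts to the Boltzmann equation the method of compressing mass into many small balls, by which Cianfrocca and Modena obtained generic non-existence for the continuity equation.
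\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Boltzmann equation for hard spheres,
\begin{equation}\label{eq:B}
\partial_t f+v\cdot\nabla_x f=Q^+(f,f)-Q^-(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
with $x\in\T^3=\R^3/\Z^3$ and $v\in\R^3$. The gain and loss terms are
\begin{gather*}
Q^+(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}f(v')g(v_*')\,|v-v_*|\,d\sigma\,dv_*,\\
Q^-(f,g)=f\,Lg,\qquad Lg(v)=\int_{\R^3}g(v_*)\,|v-v_*|\,dv_*,
\end{gather*}
where $d\sigma$ is the uniform probability measure and $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. Notice that $Q^+(f,g)=Q^+(g,f)$. We write
\[
\jv=(1+|v|^2)^{1/2},\qquad \Tr=\partial_t+v\cdot\nabla_x,\qquad f^\sharp(t,x,v)=f(t,x+tv,v).
\]
Integrals with no indicated variables are over $\T^3\times\R^3$. The entropy and its dissipation are
\[
H(f)=\int f\log f,\qquad
D(f)=\frac14\int (f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,|v-v_*|\,d\sigma\,dv_*\,dv\,dx .
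\]

\subsection{Renormalized and distributional solutions}

Fix once and for all $p\in[1,6/5]$. Let $\X$ be the set of nonnegative $f_0\in L^p(\T^3\times\R^3)$ with $\int f_0(\jv^2+|\log f_0|)<\infty$. It is a complete metric space for the distance
\[
d_\X(f,g)=\int|f-g|\jv^2+\int|f\log f-g\log g|+\|f-g\|_{L^p}.
\]
The main case is $p=1$, in which $\X$ is the space of all data of finite mass, energy and entropy. The other values of $p$ are included to show that some additional integrability does not help.

\begin{definition}\label{def:sol}
A \emph{DiPerna--Lions solution} (or simply a \emph{solution}) with datum $f_0\in\X$ is a nonnegative $f\in C([0,\infty);L^1(\T^3\times\R^3))$ with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} For a.e.\ $(x,v)$, the functions $Q^\pm(f,f)^\sharp$ belong to $L^1_{\rm loc}([0,\infty))$ and
\[
f^\sharp(t)=f_0+\int_0^t\big(Q^+(f,f)-Q^-(f,f)\big)^\sharp\,ds\qquad\text{for all }t\ge0 .
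\]
\item\label{S2} There is a weakly* measurable family $\mathfrak m(t)$ of measures on $\T^3$, with values in the positive semidefinite symmetric matrices, such that
\[
\partial_t\!\int f\,dv+\div_x\!\int vf\,dv=0,\qquad
\partial_t\!\int vf\,dv+\div_x\Big(\int v\otimes v\,f\,dv+\mathfrak m\Big)=0
\]
in distributions, and $\int|v|^2f(t)+\tr\mathfrak m(t)(\T^3)\le\int|v|^2f_0$ for a.e.\ $t$.
\item\label{S3} $H(f(t))+\int_0^tD(f)\,ds\le H(f_0)$ for all $t\geq0$.
\end{enumerate}
\end{definition}

Under these bounds, \ref{S1} is equivalent to the renormalized formulation of \eqref{eq:B}. Solutions exist for every datum in $\X$, by the work of DiPerna and Lions \cite{DL89,DL91}, completed by Lions and Masmoudi \cite{LM01} as regards \ref{S2}.

Renormalization is used because the collision operator is quadratic and local in $x$, whereas the a priori bounds control little more than the $L^1$ norm of $f$. A renormalized solution is a \emph{distributional solution} in the usual sense when
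\begin{equation}\label{eq:distr}
Q^\pm(f,f)\in L^1_{\rm loc}\big((0,\infty)\times\T^3\times\R^3\big),
\end{equation}
see \cite{DL89}. To test the equation up to the initial time one needs the same property on $[0,\infty)$. A basic question left open by the theory (see the discussions in \cite{Ce05,Vi02}) is whether renormalization is only a device of the proof. Do DiPerna--Lions solutions satisfy \eqref{eq:distr}? If not all of them do, is there at least one that does for every datum? We show that both questions have a negative answer.

\subsection{Residuality of non-existence}

\begin{definition}
Let $t_*\ge0$. A solution $f$ is \emph{singular at time $t_*$} if
\[
\int_{t_*}^{t_*+\tau}\!\!\int_U\int_VQ^+(f,f)\,dv\,dx\,dt=\int_{t_*}^{t_*+\tau}\!\!\int_U\int_VQ^-(f,f)\,dv\,dx\,dt=+\infty
\]
for all $\tau>0$ and all nonempty open sets $U\subseteq\T^3$, $V\subseteq\R^3$. We set
\[
\Sing_{t_*}:=\{f_0\in\X:\text{ every solution with datum $f_0$ is singular at time }t_*\}.
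\]
\end{definition}

\begin{maintheorem}[Residuality of non-existence]\label{thm:A}
The set $\Sing_0$ is residual\footnote{That is, its complement is \emph{meager}: it is covered by countably many closed sets with empty interior. By Baire's theorem, a residual subset of a complete metric space is dense.} in $\X$.
\end{maintheorem}

Thus a typical datum has no solution with integrable collision terms, however small the time interval and the region of phase space.

\subsection{Density of counterexamples at positive times}

Theorem \ref{thm:A} leaves open the possibility that only an initial layer is at fault and that \eqref{eq:distr} still holds. Our second result excludes this.

\begin{maintheorem}[Density of counterexamples]\label{thm:B}
The following holds.
\begin{enumerate}[label=(\roman*)]
\item The set $\bigcup_{t_*>0}\Sing_{t_*}$ is dense in $\X$. In particular, for a dense set of data no solution satisfies \eqref{eq:distr}.
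\item There is an absolute constant $a_0>0$ such that, for every $t_*>0$, the closure of $\Sing_{t_*}$ contains every measurable $f_0$ with $0\le f_0\le a_0t_*^{-1}e^{-|v|^2}$. In particular $\Sing_{t_*}\ne\emptyset$ for every $t_*>0$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The relative entropy with respect to a Maxwellian $M(v)$ is continuous on $\X$. Hence there are counterexamples to \eqref{eq:distr} with arbitrarily small relative entropy.
\end{remark}

\begin{remark}
The theorems concern the gain and loss terms separately, as in \eqref{eq:distr}. We do not decide whether cancellations can make their difference locally integrable. We say nothing about solutions violating \ref{S2} or \ref{S3}, and we do not claim that the set in Theorem \ref{thm:B}(i) is residual.
\end{remark}

\subsection{The strategy}

Cianfrocca and Modena \cite{CM25} proved that, for a generic vector field in $L^1_tL^q_x$, the continuity equation has no nontrivial local solution in the dual Lebesgue class. They cover the set where existence holds by countably many sets which are closed by weak compactness. Each of these has empty interior, because a small, rapidly oscillating perturbation compresses the mass into a periodic array of tiny balls and so inflates the norm of the solution. We use the same scheme, with the number of collisions in place of the norm.

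Here there is no vector field to perturb, so the compression has to be encoded in the datum. We add many thin beams of particles, aimed at the points of a fine lattice, which reach their targets at a common time $t_0$. Heuristically, in a cloud of mass $m$ and radius $\lambda$ each particle collides about $m/\lambda^2$ times, while the entropy per particle is only about $\log(m/\lambda^3)$.

The difficulty is that the beams must cross the surrounding gas and one another, and that solutions need not be unique. We argue in two stages. Until shortly before $t_0$, every solution lies below an explicit barrier. After that we have no pointwise bound, but the conservation laws force the beams to collapse, whatever the collisions do. The entropy inequality then prevents the resulting clouds from being cold, so their particles must collide.

\subsection{Comments on literature}

Integrability of the collision terms is known in several restricted regimes: for short times below a Maxwellian \cite{KS78}, near vacuum \cite{IS84,Ar11}, near equilibrium \cite{Uk74}, and for large data depending on one space variable, with truncated kernels \cite{Ce05}. Non-uniqueness for the periodic hard-sphere equation has recently been obtained in \cite{OA1,OA2}. The solutions constructed there have integrable gain and loss terms (on an initial interval in \cite{OA1}, on all bounded intervals in \cite{OA2}), so they do not bear on \eqref{eq:distr}. We know of no earlier datum of finite mass, energy and entropy for which \eqref{eq:distr} was shown to fail.

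Several of our tools are classical. Barriers for the gain term, and travelling Maxwellians as barriers, come from Kaniel and Shinbrot \cite{KS78} and Illner and Shinbrot \cite{IS84}; see also \cite{BGGL16}. Lemma \ref{l:comparison} is a variant of the weak--strong uniqueness of Lions \cite{Li94}. The collapse estimate is a localized form of the bound on $\int|x-tv|^2f$ used in \cite{DL89}. Besides \cite{CM25}, Baire arguments have been used for generic non-existence in nonlinear PDE by Guerra, Koch and Lindberg \cite{GKL}, and for generic well-posedness by Galeati \cite{Ga26}.

\medskip

Section \ref{s:barriers} contains the comparison tools needed for both theorems. In Section \ref{s:non-existence} we state the Main Proposition, deduce Theorem \ref{thm:A} from it, and then prove it. Theorem \ref{thm:B} is proven in Section \ref{s:density}.

\section{Barriers and splitting of solutions}\label{s:barriers}

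We will often use that $|v-v_*|\le\jv\js$ and $|v'|^2+|v_*'|^2=|v|^2+|v_*|^2$. If $M$ is a Maxwellian in $v$, then $M'M_*'=MM_*$ and so $Q^+(M,M)=M\,LM$.

\begin{definition}
A \emph{barrier} on a compact interval $J$ is a $C^1$ function $\Gamma$ on $J\times\T^3\times\R^3$ such that
\[
\Tr\Gamma\ge Q^+(\Gamma,\Gamma),\qquad C^{-1}\le\Gamma\,e^{\beta(t)|v|^2}\le C
\]
for some $C>0$ and some continuous $\beta:J\to(0,\infty)$. A datum $f_0$ is \emph{$T$-regular} if $ce^{-|v|^2/c}\le f_0\le\Gamma(0)$ for some $c>0$ and some barrier $\Gamma$ on $[0,T]$.
\end{definition}

\begin{lemma}\label{l:gauss}
For every $\beta>0$ there is $C_\beta>0$ such that, for all $a>0$ and $t'\geq 0$, the function
\[
\Gamma=a\exp\big(-\beta|v|^2+C_\beta a(t-t')\jv^2\big)
\]
is a barrier on $[t',t'+\beta/(2C_\beta a)]$. Moreover, the data which are $T$-regular for some $T>0$ are dense in $\X$.
\end{lemma}

\begin{proof}
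On the given interval $\Gamma\le ae^{\beta/2}e^{-\beta|v|^2/2}$. Hence $L\Gamma\le C_\beta a\jv$ for a suitable $C_\beta$, and $Q^+(\Gamma,\Gamma)=\Gamma\,L\Gamma\le\Tr\Gamma$.

Given $f_0\in\X$, set $f_k=\min(f_0,k)\mathbf 1_{|v|\le k}+e^{-|v|^2}/k$. By the first part, $f_k$ is $T_k$-regular for some $T_k>0$. We have $f_k\to f_0$ in $\X$ by dominated convergence. Indeed $f_k\le f_0+e^{-|v|^2}$, and the negative part of $f_k\log f_k$ is controlled by the inequality
\begin{equation}\label{eq:young}
-\xi\log\xi\le\xi\Psi+e^{-\Psi}\qquad(\xi,\Psi\ge0)
\end{equation}
with $\Psi=|v|^2$.
\end{proof}

The next lemma separates from a solution the particles whose collision history involves only a prescribed bounded part of the gas.

\begin{lemma}\label{l:split}
Let $f$ be a solution, $\Gamma$ a barrier on $[t',t'']$, and $0\le r_1\le\min(f(t'),\Gamma(t'))$. Then $f=r+b$ on $[t',t'']$, where $b\ge0$, $0\le r\le\Gamma$, $r(t')=r_1$ and, along a.e.\ characteristic,
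\begin{equation}\label{eq:r}
\Tr r=Q^+(r,r)-r\,Lf .
\end{equation}
Setting $S:=r\,Lb\ge0$, for $\chi\in\{1,v_1,v_2,v_3,|v|^2\}$ we have
\begin{equation}\label{eq:rmom}
\partial_t\!\int\chi r\,dv+\div_x\!\int\chi vr\,dv=-\int\chi S\,dv,
\end{equation}
and
\begin{equation}\label{eq:S}
\int\jv^2S\,dv\le\Big(\sup_{t,x}\int\jv^3\Gamma\,dv\Big)\int\jv^2b\,dv .
\end{equation}
\end{lemma}

\begin{proof}
Since $Lf\in L^1_{\rm loc}$, the function $E(s,t)=\exp(-\int_s^t(Lf)^\sharp)\in(0,1]$ is defined for a.e.\ $(x,v)$. By \ref{S1} and the definition of a barrier,
\begin{align}
f^\sharp(t)&=f^\sharp(t')E(t',t)+\int_{t'}^tQ^+(f,f)^\sharp(s)E(s,t)\,ds,\label{eq:duhamel}\\
\Gamma^\sharp(t)&\ge\Gamma^\sharp(t')E(t',t)+\int_{t'}^tQ^+(\Gamma,\Gamma)^\sharp(s)E(s,t)\,ds.\notag
\end{align}
Set $r^0=0$, and define $r^{k+1}$ by the right-hand side of \eqref{eq:duhamel} with $f(t')$ replaced by $r_1$ and $Q^+(f,f)$ by $Q^+(r^k,r^k)$. By induction $r^k\le r^{k+1}\le\min(f,\Gamma)$. The monotone limit $r$ solves \eqref{eq:r}.

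Both terms on the right of \eqref{eq:r} lie in $L^\infty_tL^1_{x,v}$ with every polynomial weight in $v$, because $r\le\Gamma$. Their difference equals $Q^+(r,r)-Q^-(r,r)-S$. Since $\chi$ is a collision invariant, \eqref{eq:rmom} follows. Finally \eqref{eq:S} follows from $Lb\le\jv\int\js b\,dv_*$.
\end{proof}

\begin{lemma}\label{l:comparison}
Let $f_0$ be $T$-regular with barrier $\Gamma$, and let $f$ be any solution with datum $f_0$. Then, for $t\in[0,T]$,
\begin{equation}\label{eq:sandwich}
f_0(x-tv,v)\exp\Big(-\jv\int_0^t\sup_y\int\js\Gamma(s,y,v_*)\,dv_*\,ds\Big)\le f(t,x,v)\le\Gamma(t,x,v).
\end{equation}
Moreover $\int|v|^2f(T)=\int|v|^2f_0$, and $H(f(t))\le H(f(T))$ for all $t\ge T$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:split} on $[0,T]$ with $r_1=f_0$. By \ref{S2}, \eqref{eq:rmom} and \eqref{eq:S}, for a.e.\ $t$
\[
\int\jv^2b(t)\le\int_0^t\!\int\jv^2S\le C\int_0^t\!\int\jv^2b .
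\]
By Gronwall's lemma $b=0$. This gives the upper bound in \eqref{eq:sandwich} and, by \eqref{eq:rmom}, the conservation of energy. The lower bound then follows from \eqref{eq:duhamel}.

In particular $f$ has Gaussian decay on $[0,T]$ and $|\log f|\le C\jv^2$ there. We may therefore apply the chain rule along characteristics and symmetrize the collision integral, obtaining $H(f(T))+\int_0^TD(f)=H(f_0)$. Subtracting this from \ref{S3} gives the last statement.
\end{proof}

\section{Residuality of non-existence}\label{s:non-existence}

We begin with the closedness lemma. We then state the Main Proposition and use it to prove Theorem \ref{thm:A}. Its proof occupies Section \ref{ss:main}.

\subsection{A preliminary lemma}

We use the weak stability theorem of DiPerna and Lions in the following form. See \cite{DL89} for the equation and the convergence of velocity averages, \cite{DL91} for \ref{S3}, and \cite{LM01} and \cite[Chapter 2]{SR09} for \ref{S2} and the periodic setting.

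\begin{theorem}[DiPerna, Lions]\label{thm:DL}
Let $f_0^k\to f_0$ in $\X$ and let $f^k$ be solutions with data $f_0^k$. Then there is a solution $f$ with datum $f_0$ such that, along a subsequence, $f^k\rightharpoonup f$ weakly and $Lf^k\to Lf$ strongly in $L^1((0,T)\times\T^3\times B_R)$, for all $T,R>0$.
\end{theorem}

The defect measure of $f$ is the weak* limit of $\int v\otimes v\,f^k\,dv+\mathfrak m^k$, minus $\int v\otimes v\,f\,dv$. It is positive semidefinite by lower semicontinuity.

\begin{lemma}\label{l:closed}
For every bounded open set $O\subset(0,\infty)\times\T^3\times\R^3$ and every $M>0$, the set
\[
F_{O,M}:=\Big\{f_0\in\X:\ \text{some solution with datum $f_0$ has }\int_OQ^-(f,f)\le M\Big\}
\]
is closed in $\X$.
\end{lemma}

\begin{proof}
Let $f_0^k\in F_{O,M}$ converge to $f_0$, let $f^k$ be corresponding solutions, and let $f$ be given by Theorem \ref{thm:DL}. We may assume that $Lf^k\to Lf$ a.e.\ in $O$. The $f^k$ are equi-integrable on $O$, so Egorov's theorem gives, for every $j\in\N$,
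\[
\int_Of\min(Lf,j)=\lim_k\int_Of^k\min(Lf^k,j)\le M .
\]
We conclude by letting $j\to\infty$.
\end{proof}

\subsection{Main Proposition and proof of Theorem \ref{thm:A}}

\begin{proposition}[Main Proposition]\label{prop:main}
Let $0\le t_*<T$ and let $\bar f_0$ be $T$-regular. Let $U\subset\T^3$ and $V\subset\R^3$ be open balls, and let $\tau,\delta,M>0$. Then there are $t_1>t_*$ and a $t_1$-regular datum $f_0$ with $d_\X(f_0,\bar f_0)<\delta$, such that every solution $f$ with datum $f_0$ satisfies
\[
\int_{t_*}^{t_*+\tau}\!\!\int_U\int_VQ^-(f,f)\,dv\,dx\,dt>M .
\]
\end{proposition}

The new datum is still regular beyond $t_*$. This allows us to run the Baire argument inside the complete metric space
\[
\Y_{t_*}:=\text{closure in $\X$ of }\{f_0:\ f_0\text{ is $T$-regular for some }T>t_*\}.
\]
By Lemma \ref{l:gauss}, $\Y_0=\X$. Theorem \ref{thm:A} is therefore the case $t_*=0$ of the following statement.

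\begin{proposition}\label{prop:baire}
For every $t_*\ge0$, the set $\Sing_{t_*}\cap\Y_{t_*}$ is residual in $\Y_{t_*}$.
\end{proposition}

\begin{proof}[Proof assuming Proposition \ref{prop:main}]
Let $\mathcal O$ be the countable family of sets $(t_*,t_*+1/k)\times U\times V$, where $k\in\N$ and $U,V$ are open balls with rational centers and radii.

\medskip
\underline{\textit{Claim 1.}} \textit{We have $\X\setminus\Sing_{t_*}\subseteq\bigcup_{O\in\mathcal O}\bigcup_{M\in\N}F_{O,M}$.}

\smallskip
Let $f_0\notin\Sing_{t_*}$. For some solution $f$, one of $Q^\pm(f,f)$ is integrable on a set $(t_*,t_*+\tau)\times U\times V$. Let $0\le\chi\in C^1_c(U\times V)$. Differentiating $(\chi f)^\sharp$ by \ref{S1} and using Tonelli's theorem, we get
\[
\int_{t_*}^{t_*+\tau}\!\!\int\chi\,Q^-(f,f)\le\int_{t_*}^{t_*+\tau}\!\!\int\big(\chi\,Q^+(f,f)+f\,|v\cdot\nabla_x\chi|\big)+\int\chi f(t_*).
\]
Hence in either case $Q^-(f,f)$ is integrable on some $O\in\mathcal O$.

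\medskip
\underline{\textit{Claim 2.}} \textit{Each $F_{O,M}\cap\Y_{t_*}$ is closed in $\Y_{t_*}$.}

\smallskip
This follows from Lemma \ref{l:closed}.

\medskip
\underline{\textit{Claim 3.}} \textit{Each $F_{O,M}\cap\Y_{t_*}$ has empty interior in $\Y_{t_*}$.}

\smallskip
Every nonempty open subset of $\Y_{t_*}$ contains a datum $\bar f_0$ which is $T$-regular for some $T>t_*$. By Proposition \ref{prop:main}, there are elements of $\Y_{t_*}\setminus F_{O,M}$ arbitrarily close to $\bar f_0$.
\end{proof}

\subsection{Proof of the Main Proposition}\label{ss:main}

We first estimate the gain term on a lattice of narrow Gaussians (Lemma \ref{l:lattice}). We then define the beams and build a barrier for the perturbed datum, valid until shortly before the focusing time (Lemma \ref{l:barrier}). Finally we follow an arbitrary solution through the collapse and count its collisions.

We will use Carleman's representation \cite{Ca57}: for measurable $F\ge0$,
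\begin{equation}\label{eq:carleman}
\iint F(v',v_*')\,|v-v_*|\,d\sigma\,dv_*=\frac1\pi\int_{\R^3}\frac1{|v-v'|}\int_{\Pi(v,v')}F(v',v_*')\,dS(v_*')\,dv',
\end{equation}
where $\Pi(v,v')$ is the plane through $v$ orthogonal to $v'-v$, and $v_*=v'+v_*'-v$.

\begin{lemma}\label{l:lattice}
Let $0<w\le h$, let $u$ range over a translate of $h\Z^3$, and set
\[
\theta_u(v)=\exp\Big(-\frac{|u|^2}2-\frac{|v-u|^2}{2w^2}\Big).
\]
Then, with an absolute constant $C$ and for all $v\in\R^3$,
\begin{align}
\sum_u\int\theta_u(v')\,dv'&\le Cw^3(1+h^{-3}),\label{eq:lat1}\\
\sum_u\int\frac{\theta_u(v')}{|v-v'|}\,dv'&\le C(w^2+w^3h^{-3}),\label{eq:lat2}\\
\sum_{u\ne u'}Q^+(\theta_u,\theta_{u'})(v)&\le Cw^5(1+h^{-5}).\label{eq:lat3}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{eq:lat1} follows from $\sum_ue^{-|u|^2/2}\le C(1+h^{-3})$. Next,
\[
\int\frac{\theta_u(v')}{|v-v'|}\,dv'\le\frac{Cw^3e^{-|u|^2/2}}{w+|v-u|}.
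\]
A ball of radius $R\ge h/2$ contains at most $C(R/h)^3$ lattice points. Treating separately the points with $|u-v|\le1$ and those with $|u-v|>1$, we find
\begin{equation}\label{eq:far}
\sum_{|u-v|\ge h/2}\int\frac{\theta_u(v')}{|v-v'|}\,dv'\le Cw^3(1+h^{-3}).
\end{equation}
At most one lattice point has $|u-v|<h/2$, and it contributes at most $Cw^2$. Since $w^3(1+h^{-3})\le w^2+2w^3h^{-3}$ (use $w\le1$, or else $w\le h$ and $h^{-1}\le 1$ together with the sharper bound $Cw^3/h$ for the left side of \eqref{eq:far} when $h\ge1$), this proves \eqref{eq:lat2}.

For a plane $\Pi$ we have
\[
\int_\Pi\theta_u\,dS=2\pi w^2e^{-|u|^2/2}e^{-\dist(u,\Pi)^2/(2w^2)}.
\]
Choose a coordinate direction along which the unit normal of $\Pi$ has a component of modulus at least $1/\sqrt3$. On each lattice line in this direction, the signed distances to $\Pi$ are spaced by at least $h/\sqrt3\ge w/\sqrt3$. Summing first along each line and then over the lines gives
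\begin{equation}\label{eq:plane}
\sum_u\int_\Pi\theta_u\,dS\le Cw^2(1+h^{-2}).
\end{equation}
If $u\ne u'$, at least one of the two points is at distance $\ge h/2$ from $v$. By the symmetry of $Q^+$, the sum in \eqref{eq:lat3} is at most $2\sum_{|u-v|\ge h/2}Q^+(\theta_u,\sum_{u'}\theta_{u'})(v)$. Now \eqref{eq:lat3} follows from \eqref{eq:carleman}, \eqref{eq:far} and \eqref{eq:plane}.
\end{proof}

\subsubsection*{The beams}
Let $\Gamma$ be a barrier for $\bar f_0$ on $[0,T]$, with exponent $\beta(t)\in[\beta_-,\beta_+]$, $\beta_->0$. Write $V=B_\varrho(V_0)$, and fix $t_0$ with $t_*<t_0<\min(T,t_*+\tau)$. For a large integer $n$ set
\begin{equation}\label{eq:param}
\ell=n^{-47},\quad s_1=n^{-68},\quad\lambda=n^{-100},\quad A=n^{130},\quad t_1=t_0-s_1 .
\end{equation}
Here $\ell$ is the spacing of the targets, $s_1$ the duration of the second stage, $\lambda$ the radius of the clouds and $A$ the height of the beams.

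Let $Z\subset\T^3$ be the set of points of $\ell\Z^3$ lying in the ball concentric with $U$ and of half the radius. Let $N=\#Z\simeq\ell^{-3}$, and let $\tilde Z\subset\R^3$ be the periodic lift of $Z$. The total mass of the beams will be of order
\[
\e:=NA\lambda^3\simeq n^{-29}.
\]
Let $\kappa\ge2\beta_++4$ be a constant, to be fixed independently of $n$ in Step 1 below. Define
\begin{gather*}
G_z(t,x,v)=A\exp\Big(-\kappa|v-V_0|^2-\frac{|x+(t_0-t)v-z|^2}{\lambda^2}\Big),\\
G=\sum_{z\in\tilde Z}G_z,\qquad f_0=\bar f_0+G(0).
\end{gather*}
From now on $n$ is large. Constants $c,C>0$ may depend on $\bar f_0,\Gamma,t_0,U,V,\kappa$, but not on $n$ or on the solution under consideration.

The function $G$ is smooth and periodic in $x$, and
\begin{equation}\label{eq:G}
\Tr G=0,\qquad G\le CAe^{-\kappa|v-V_0|^2},\qquad\int_{\T^3}G\,dx=\pi^{3/2}\e\,e^{-\kappa|v-V_0|^2}.
\end{equation}
By the Gaussian lower bound on $\bar f_0$ and the mean value theorem,
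\[
|f_0\log f_0-\bar f_0\log\bar f_0|\le CG(0)\,(\log n+\jv^2).
\]
Also $\int G(0)^p\le C\e A^{1/5}\le Cn^{-3}$. Hence
\begin{equation}\label{eq:close}
d_\X(f_0,\bar f_0)\to0\qquad\text{as }n\to\infty .
\end{equation}

\begin{lemma}\label{l:barrier}
There is $\alpha\in C^1([0,t_1])$, with $\alpha(0)=0$ and $0\le\alpha\le Cn^{-2}$, such that
\[
\tilde\Gamma=e^{\alpha(t)\jv^2}(\Gamma+G)
\]
is a barrier on $[0,t_1]$. In particular $f_0$ is $t_1$-regular. Moreover
\begin{equation}\label{eq:depth}
\int_0^{t_1}\sup_x\int\jv e^{\alpha\jv^2}G\,dv\,dt\le Cn^{-29}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $(t,x)$ with $t\le t_1$, and set
\[
s=t_0-t,\qquad w=\lambda/s,\qquad h=\ell/s,\qquad u_z=(z-x)/s .
\]
Then $w\le\min(h,1/2)$, and the points $u_z$ lie in a translate of $h\Z^3$. Let $\hat G_z:=e^{\beta_+|v|^2}G_z$. By the choice of $\kappa$, and since $2|v|^2+2|v-u|^2\ge|u|^2$,
\begin{equation}\label{eq:hat}
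\hat G_z\le CAe^{-2|v|^2-|v-u_z|^2/w^2}\le CAe^{-|u_z|^2/2}\,\theta_{u_z}.
\end{equation}

Suppose that $0\le\alpha\le\beta_-/2$. Denote by $Q^+_\alpha$ the operator $Q^+$ with the additional factor $e^{\alpha\js^2}$ under the integral. Conservation of energy in collisions gives
\[
Q^+(\tilde\Gamma,\tilde\Gamma)=e^{\alpha\jv^2}Q^+_\alpha(\Gamma+G,\Gamma+G).
\]
Since $\Tr G=0$ and $\Tr\Gamma\ge Q^+(\Gamma,\Gamma)$, the inequality $\Tr\tilde\Gamma\ge Q^+(\tilde\Gamma,\tilde\Gamma)$ follows from
\begin{equation}\label{eq:goal}
Q^+_\alpha(\Gamma+G,\Gamma+G)-Q^+(\Gamma,\Gamma)\le\alpha'(t)\jv^2(\Gamma+G).
\end{equation}
We split the left-hand side into four terms. Below $\beta=\beta(t)$, and we use that $\Gamma\simeq e^{-\beta|v|^2}$.

\smallskip
\emph{Background with background.} Since $e^{\alpha\js^2}-1\le\alpha\js^2e^{\alpha\js^2}$,
\[
(Q^+_\alpha-Q^+)(\Gamma,\Gamma)\le Ce^{-\beta|v|^2}\int\alpha\js^2e^{-\beta_-|v_*|^2/2}|v-v_*|\,dv_*\le C\alpha\jv\Gamma .
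\]

\emph{Beams with background.} We have
\[
G(v')\Gamma(v_*')e^{\alpha\js^2}\le Ce^{-\beta|v|^2}e^{-\beta_-|v_*|^2/2}\sum_z\hat G_z(v').
\]
As $v_*'$ runs over $\Pi(v,v')$, $v_*$ runs over a parallel plane, and the integral of $e^{-\beta_-|v_*|^2/2}$ over any plane is at most $C$. By \eqref{eq:carleman}, \eqref{eq:hat} and \eqref{eq:lat2},
\[
Q^+_\alpha(G,\Gamma)\le CA(w^2+w^3h^{-3})\,\Gamma=C\big(A\lambda^2s^{-2}+n^{-29}\big)\Gamma .
\]

\emph{A beam with itself.} Each $G_z$ is a Maxwellian in $v$. Hence, by \eqref{eq:hat},
\[
\sum_zQ^+_\alpha(G_z,G_z)=\sum_zG_z\int G_z(v_*)e^{\alpha\js^2}|v-v_*|\,dv_*\le CAw^3\jv G\le CA\lambda^2s^{-2}\jv G .
\]

\emph{Two different beams.} We have
\[
G_z(v')G_{z'}(v_*')e^{\alpha\js^2}\le Ce^{-\beta|v|^2}\hat G_z(v')\hat G_{z'}(v_*').
\]
If $z\ne z'$, then $|u_z|^2+|u_{z'}|^2\ge h^2/2$. By \eqref{eq:hat} and \eqref{eq:lat3},
\[
\sum_{z\ne z'}Q^+_\alpha(G_z,G_{z'})\le CA^2e^{-h^2/4}w^5(1+h^{-5})\,\Gamma\le CA^2(\lambda/\ell)^5\,\Gamma=Cn^{-5}\Gamma .
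\]

\smallskip
Therefore \eqref{eq:goal} holds if $\alpha$ solves
\[
\alpha'=C_1\big(\alpha+A\lambda^2(t_0-t)^{-2}+n^{-5}\big),\qquad\alpha(0)=0,
\]
with a suitable $C_1$ independent of $n$. On $[0,t_1]$ the solution satisfies
\[
0\le\alpha\le C(A\lambda^2/s_1+n^{-5})\le Cn^{-2},
\]
so that indeed $\alpha\le\beta_-/2$. By \eqref{eq:G}, $\tilde\Gamma$ is comparable to $e^{-(\beta-\alpha)|v|^2}$, with constants depending on $n$. Thus $\tilde\Gamma$ is a barrier, and $\bar f_0\le f_0\le\tilde\Gamma(0)$.

Finally, by \eqref{eq:hat} and \eqref{eq:lat1}, the integrand in \eqref{eq:depth} is at most $C(A\lambda^3s^{-3}+n^{-29})$. Since $A\lambda^3s_1^{-2}=n^{-34}$, \eqref{eq:depth} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $f$ be any solution with datum $f_0$. By \eqref{eq:close} and Lemma \ref{l:barrier}, it remains to bound its collisions from below. We will show that
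\begin{equation}\label{eq:count}
\int_{t_0-\lambda}^{t_0}\int_U\int_VQ^-(f,f)\,dv\,dx\,dt\ge cn .
\end{equation}

\medskip
\textit{Step 1 (the state at time $t_1$ and the choice of $\kappa$).}
Choose $C_2$, independent of $n$ and $\kappa$, such that
\[
\mu(v):=C_2e^{-\beta_-|v|^2/2}\ge e^{\alpha\jv^2}\Gamma .
\]
Set
\[
r_1=\min(f(t_1),\mu),\qquad b_1=f(t_1)-r_1,\qquad m_1=\int b_1 .
\]
By Lemma \ref{l:comparison} for the barrier $\tilde\Gamma$, and by \eqref{eq:depth}, there is $C_3$ independent of $n$ and $\kappa$ such that, for $n$ large,
\begin{equation}\label{eq:b1}
e^{-C_3\jv}G(t_1)-\mu\le b_1\le e^{\jv^2}G(t_1).
\end{equation}
By \eqref{eq:G} and the upper bound for $f$,
\begin{equation}\label{eq:b1up}
\int\jv^2b_1\le C\e,\qquad f(t_1)\le CA .
\end{equation}

Consider the set where $|v-V_0|\le\varrho/2$ and $\dist(x+s_1v,Z)\le\lambda$. Its measure is comparable to $\e/A$, and on it $G(t_1)\ge Ae^{-1-\kappa|v-V_0|^2}$. Integrating the lower bound in \eqref{eq:b1} over this set, we get for $n$ large
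\[
m_1\ge c_4\kappa^{-3/2}\e .
\]
The upper bound in \eqref{eq:b1} and \eqref{eq:G} give
\[
\int_{|v-V_0|>\varrho/2}|v-V_0|^2b_1\le C_4\e\,e^{-\kappa\varrho^2/4}.
\]
Here $c_4,C_4$ are independent of $n$ and $\kappa$. We can thus fix $\kappa$ so large that
\begin{equation}\label{eq:b1low}
m_1\ge c\e,\qquad\int|v-V_0|^2b_1\le\frac{\varrho^2}3\,m_1 .
\end{equation}

\medskip
\textit{Step 2 (splitting off the background).}
Since $s_1\to0$, Lemma \ref{l:gauss} provides a barrier on $[t_1,t_0]$ which equals $\mu$ at time $t_1$ and is at most $Ce^{-c|v|^2}$. Let $f=r+b$ and $S$ be given by Lemma \ref{l:split} for this barrier and for $r_1$. Subtracting \eqref{eq:rmom} from \ref{S2}, we obtain on $(t_1,t_0)$
\begin{equation}\label{eq:bmom}
\begin{aligned}
\partial_t\!\int b\,dv+\div_x\!\int vb\,dv&=\int S\,dv,\\
\partial_t\!\int vb\,dv+\div_x\Big(\int v\otimes v\,b\,dv+\mathfrak m\Big)&=\int vS\,dv .
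\end{aligned}
\end{equation}
By Lemma \ref{l:comparison}, $f(t_1)$ and $f_0$ have the same energy. Hence, for a.e.\ $t\in(t_1,t_0)$,
\begin{equation}\label{eq:ben}
\int|v|^2b(t)+\tr\mathfrak m(t)(\T^3)\le\int|v|^2b_1+\int_{t_1}^t\!\int|v|^2S .
\end{equation}
From \eqref{eq:S}, \eqref{eq:b1up}, \eqref{eq:bmom}, \eqref{eq:ben} and Gronwall's lemma we get
\begin{equation}\label{eq:Sigma}
\int\jv^2b(t)\le C\e,\qquad\Sigma:=\int_{t_1}^{t_0}\!\!\int\jv^2S\le Cs_1\e .
\end{equation}
Thus the mass of $b$ does not decrease, its mass and momentum change by at most $\Sigma$, and its energy increases by at most $\Sigma$. By \eqref{eq:b1low}, for a.e.\ $t\in(t_1,t_0)$,
\begin{equation}\label{eq:inV}
\int b(t)\ge m_1,\qquad\int|v-V_0|^2b(t)\le\frac{\varrho^2}2\,m_1 .
\end{equation}

\medskip
\textit{Step 3 (collapse).}
Let $R=ns_1=n^{-67}<\ell/2$, and set
\[
\varphi(x)=\tfrac12\min\big(\dist(x,Z),R\big)^2 .
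\]
We claim that
\begin{equation}\label{eq:collapse}
\int\varphi\,b(t)\le C\e\lambda^2\qquad\text{for }t\in[t_0-\lambda,t_0].
\end{equation}
The function $\varphi$ is a minimum of functions whose Hessian is at most the identity $I$. Hence $D^2\varphi\le I$ in distributions. Moreover $0\le\varphi\le R^2/2$ and $|\nabla\varphi|\le R$. The mollifications $\psi$ of $\varphi$ satisfy the same three bounds.

Put $j(t)=\int\psi b$ and $q(t)=\int b\,v\cdot\nabla\psi$. These are continuous in $t$. The tensor $\int v\otimes v\,b\,dv+\mathfrak m$ is positive semidefinite, so \eqref{eq:bmom} and \eqref{eq:ben} give
\[
j'=q+\int S\psi,\qquad q'\le\int|v|^2b_1+\Sigma+\int S\,v\cdot\nabla\psi .
\]
We integrate twice and let $\psi\to\varphi$, the gradients converging boundedly a.e. With $\zeta=t-t_1\le s_1\le R$, this yields
\begin{equation}\label{eq:virial}
\int\varphi\,b(t)\le\int\Phi\,b_1+2R^2\Sigma,\qquad
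\Phi:=\varphi+\zeta\,v\cdot\nabla\varphi+\tfrac12\zeta^2|v|^2 .
\end{equation}
By \eqref{eq:Sigma}, $R^2\Sigma\le Cn^{-202}\e\le C\e\lambda^2$.

To estimate the first term, observe that $\Phi=\frac12|x-z+\zeta v|^2$ if $|x-z|<R$ for some $z\in\tilde Z$, while $\Phi=\frac12(R^2+\zeta^2|v|^2)$ if $\dist(x,Z)>R$. In particular $0\le\Phi\le C\jv^2$ a.e. By \eqref{eq:b1} and periodicity, $\int\Phi b_1$ is at most the sum of the $N$ integrals
\[
\int_{\R^3\times\R^3}\Phi\,e^{\jv^2}G_z(t_1)\,dx\,dv,\qquad z\in Z .
\]
In each of them put $y=x+s_1v-z$. If $|v|\le n/2$ and $|y|<R/2$, then $|x-z|<R$, and so
\[
\Phi=\tfrac12|y-(t_0-t)v|^2\le|y|^2+\lambda^2|v|^2 .
\]
This region contributes at most $CA\lambda^5$. Its complement contributes at most $CA\lambda^3e^{-cn^2}\le CA\lambda^5$, by the Gaussian decay in $v$ and in $y/\lambda$. Since $NA\lambda^5=\e\lambda^2$, \eqref{eq:collapse} follows.

\medskip
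\textit{Step 4 (entropy of the clouds).}
We claim that, for a.e.\ $t\in(t_0-\lambda,t_0)$,
\begin{equation}\label{eq:ent}
\int b(t)\log_+\frac{b(t)}A\le C\e .
\end{equation}
The function $\eta(\xi)=\xi\log\xi$ is superadditive and convex. Using these two facts, Lemma \ref{l:comparison} and \eqref{eq:b1up}, we get
\begin{equation}\label{eq:ent1}
\begin{aligned}
H(r(t))+H(b(t))&\le H(f(t))\le H(f(t_1))\\
&\le H(r_1)+\int b_1\big(1+\log f(t_1)\big)\le H(r_1)+m_1\log A+C\e .
\end{aligned}
\end{equation}

Let $\tilde r(x,v)=r_1(x-(t-t_1)v,v)$, so that $H(\tilde r)=H(r_1)$. Both $r(t)$ and $\tilde r$ are at most $Ce^{-c|v|^2}$. The right-hand side of \eqref{eq:r} is bounded by $C$ in $L^1_{x,v}$, so $\|r(t)-\tilde r\|_{L^1}\le Cs_1$. On bounded intervals,
\[
|\eta(\xi)-\eta(\xi')|\le C|\xi-\xi'|^{3/4}\le C|\xi-\xi'|^{1/2}(\xi+\xi')^{1/4}.
\]
Hence, by the Cauchy--Schwarz inequality,
\[
|H(r(t))-H(r_1)|\le Cs_1^{1/2}=Cn^{-34}\le C\e .
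\]
Since $\int b(t)\ge m_1$, \eqref{eq:ent1} now gives $\int b\log(b/A)\le C\e$.

To control the negative part, apply \eqref{eq:young} with $\xi=b/A$ and $\Psi=\varphi/\lambda^2+|v|^2$. By \eqref{eq:Sigma} and \eqref{eq:collapse},
\[
\int b\log_-\frac bA\le\int\Psi b+A\int e^{-\Psi}\le C\e+CA\big(N\lambda^3+e^{-R^2/(2\lambda^2)}\big)\le C\e .
\]
This proves \eqref{eq:ent}.

\medskip
\textit{Step 5 (counting the collisions).}
Fix $t\in(t_0-\lambda,t_0)$ for which \eqref{eq:inV}, \eqref{eq:collapse} and \eqref{eq:ent} hold. For a constant $\Lambda>1$ let
\[
\Omega=\{x:\dist(x,Z)\le\Lambda\lambda\},\qquad g=b(t)\,\mathbf 1_{\{x\in\Omega,\ v\in V,\ b(t)\le\Lambda A\}} .
\]
For $n$ large, $\Omega\subset U$ and $\Lambda\lambda<R$. By the three estimates just quoted and Chebyshev's inequality,
\[
\int g\ge m_1-\frac{m_1}2-\frac{C\e}{\Lambda^2}-\frac{C\e}{\log\Lambda}.
\]
By \eqref{eq:b1low} we can fix $\Lambda$, independently of $n$, so that $\int g\ge m_1/4\ge c\e$.

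Let $\rho(x)=\int g\,dv$. Since $g\le\Lambda A$, a ball in velocity space of radius $c(\rho(x)/A)^{1/3}$ carries at most half of the mass of $g(x,\cdot)$. Therefore
\[
Lg(x,v)\ge cA^{-1/3}\rho(x)^{4/3}\qquad\text{for every }v .
\]
Using $f(t)\ge g$, H\"older's inequality and $|\Omega|\le CN\lambda^3=C\e/A$, we conclude that
\[
\int_U\int_Vf\,Lf\,dv\,dx\ge cA^{-1/3}\int_\Omega\rho^{7/3}\,dx\ge cA^{-1/3}\e^{7/3}|\Omega|^{-4/3}\ge c\e A .
\]
Integrating over $t\in(t_0-\lambda,t_0)$ gives the lower bound $c\e A\lambda\ge cn$, which is \eqref{eq:count}.

The constant $c$ does not depend on $n$ or on $f$. It thus suffices to take $n$ so large that $cn>M$, $t_1>t_*$ and $d_\X(f_0,\bar f_0)<\delta$. This completes the proof of Proposition \ref{prop:main}, and with it those of Proposition \ref{prop:baire} and Theorem \ref{thm:A}.
\end{proof}

\section{Density of counterexamples}\label{s:density}

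By Proposition \ref{prop:baire} and Baire's theorem,
\begin{equation}\label{eq:dense}
\Y_{t_*}\subseteq\overline{\Sing_{t_*}}\qquad\text{for every }t_*\ge0 .
\end{equation}
Theorem \ref{thm:B} follows once we exhibit enough elements of $\Y_{t_*}$.

\subsection{Proof of Point (i) of Theorem \ref{thm:B}}
By Lemma \ref{l:gauss}, every nonempty open subset of $\X$ contains a datum which is $T$-regular for some $T>0$. This datum belongs to $\Y_{T/2}$, so by \eqref{eq:dense} the open set meets $\Sing_{T/2}$. A solution which is singular at the time $T/2>0$ violates \eqref{eq:distr}. \qed

\subsection{Proof of Point (ii) of Theorem \ref{thm:B}}
Let $C_\beta$ be the constant of Lemma \ref{l:gauss} for $\beta=1$, and set $a_0=1/(8C_\beta)$ and $a=a_0/t_*$. Let $0\le f_0\le ae^{-|v|^2}$. For $0<\delta\le a$, the datum $f_0+\delta e^{-|v|^2}$ lies between $\delta e^{-|v|^2}$ and $2ae^{-|v|^2}$. By Lemma \ref{l:gauss} it is $T$-regular with $T=1/(4C_\beta a)=2t_*$. These data converge to $f_0$ in $\X$ as $\delta\to0$, by dominated convergence. Hence $f_0\in\Y_{t_*}$, and \eqref{eq:dense} concludes the proof. \qed

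\end{document}
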